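\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,enumerate,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainA}{Main Theorem}
\newtheorem*{mainB}{Main Theorem*}
\newtheorem*{mainC}{Main Theorem**}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dx}[1]{\,\mathrm{d}#1}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \emph{#2}\par\noindent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\let\epsilon\varepsilon

\title{On global solutions of elliptic and parabolic obstacle problems}
\author{Claude}
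\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every dimension, the global solutions with at most quadratic growth of the classical, the thin and the fractional obstacle problem, both stationary and parabolic. The coincidence set is always a convex quadric in space-time, and the solution is a polynomial or is given by an explicit integral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rescaling a free boundary problem around points that approach a singularity produces solutions defined in the whole space and, if the problem depends on time, for the whole past. We call such solutions \emph{global}. This paper determines them for the classical obstacle problem
\begin{equation}\label{eq:classical}
\Delta u-\partial_t u=\chi_{\{u>0\}},\qquad u\ge 0\qquad\text{in }\R^N\times(-\infty,T),
\end{equation}
where $T\in(-\infty,\infty]$, and for its counterpart of order $s\in(0,1)$,
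\begin{equation}\label{eq:thin}
\begin{aligned}
\operatorname{div}(y^{1-2s}\nabla u)&=y^{1-2s}\partial_t u&&\text{in }\R^N\times\{y>0\}\times(-\infty,T),\\
\min\Big\{u,\,-\lim_{y\searrow0}y^{1-2s}\partial_yu\Big\}&=0&&\text{on }\R^N\times\{y=0\}\times(-\infty,T).
\end{aligned}
\end{equation}
Equation \eqref{eq:classical} is the time-integrated form of the one-phase Stefan problem. For $s=1/2$, \eqref{eq:thin} is the thin obstacle (or Signorini) problem. For general $s$ it is the local form of the obstacle problem for $(\partial_t-\Delta)^s$, and for $(-\Delta)^s$ when $u$ is stationary, that is, independent of $t$ (cf.\ \cite{CSS,BDGP}). In both problems the \emph{coincidence set} $\cC$ is the set of those $(x,t)\in\R^N\times(-\infty,T)$ at which $u$, respectively $u|_{y=0}$, vanishes.

\subsection{Global solutions of obstacle problems}
Most is known for stationary solutions of \eqref{eq:classical} whose coincidence set has interior points. Bounded coincidence sets are ellipsoids by the work of P.~Dive \cite{Dive}, E.~DiBenedetto and A.~Friedman \cite{DF}, and A.~Friedman and M.~Sakai \cite{FS}. The planar case was settled by M.~Sakai \cite{Sakai} (see also \cite{SW}). S.~Eberle, H.~Shahgholian and G.~S.~Weiss \cite{ESW} proved that unbounded, non-cylindrical coincidence sets are paraboloids if $N\ge6$. S.~Eberle, A.~Figalli and G.~S.~Weiss \cite{EFW} then removed the restriction on the dimension, which completed the classification in this case. Exterior domains and fully nonlinear operators have recently been considered in \cite{ESWS} and \cite{CL}.

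For stationary solutions of \eqref{eq:thin}, the half-space profiles of subquadratic growth go back to \cite{ACS,CSS}. Solutions with \emph{compact} coincidence set were parametrized by polynomials in \cite{ERW}. For $s=1/2$ and quadratic growth, S.~Eberle and H.~Yu \cite{EY} showed that compact coincidence sets with interior points are ellipsoids. They left the non-compact case open.

For time-dependent solutions of \eqref{eq:classical} with quadratic growth, L.~Caffarelli, A.~Petrosyan and H.~Shahgholian \cite{CPS} proved convexity in $x$ and monotonicity in $t$. Examples have long been known in the theory of crystal growth: the traveling paraboloids of G.~P.~Ivantsov \cite{Iv} and of G.~Horvay and J.~W.~Cahn \cite{HC}, and the expanding ellipsoids of F.~S.~Ham \cite{Ham} (see also \cite{How}). All these results lead to one question:
\begin{center}
\emph{Is the coincidence set of a global solution always a convex quadric in space-time?}
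\end{center}
We show that it is, for all $N$ and all $s$.

\begin{mainA}
Let $N\ge1$ and let $u$ be either
\begin{enumerate}[(a)]
\item a solution of \eqref{eq:classical} such that $u(x,t)\le e^{o(|x|)}$ as $|x|\to\infty$, locally uniformly in $t$, or
\item a solution of \eqref{eq:thin}, for some $s\in(0,1)$, with at most quadratic growth (Definition \ref{def:solution}).
\end{enumerate}
Then there are a symmetric matrix $A\ge0$, $b\in\R^N$, $c\in\R$ and $\kappa\ge0$ such that
\[
\cC=\big\{(x,t):\ t<T,\ \tfrac12x^TAx+b\cdot x+c\le\kappa t\big\}.
\]
Conversely, each set of this form with non-empty interior occurs, in (a) and for every $s$ in (b).
\end{mainA}

Suppose that $\cC$ has interior points and that its time slices are not all $\emptyset$ or $\R^N$. Then, up to cylindrical directions, $\cC$ is a stationary ellipsoid, an expanding ellipsoid $\sqrt{t-t_0}\,E$, or a paraboloid or half-space that is stationary or advances with constant speed. Main Theorem* in section \ref{sec:known} gives a formula for $u$ itself.

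The growth condition in (a) holds automatically if $\partial_tu\le0$ (Lemma \ref{lem:growth}). Thus stationary solutions, and solutions of the supercooled Stefan problem in the form \eqref{eq:classical}, are classified without any hypothesis. The stationary case of (a) is the theorem of \cite{ESW,EFW}. We do not use that theorem, and obtain a new proof of it. To our knowledge, the time-dependent classification is new in both (a) and (b). So is the stationary classification in (b) at quadratic growth, apart from the case of \cite{EY}.

The condition in (a) is optimal. For each $\epsilon>0$ the function $\epsilon^{-2}(e^{\epsilon z}-1-\epsilon z)$, $z=(x_1+\epsilon t)_+$, solves \eqref{eq:classical} and has a shrinking coincidence set. In (b), quadratic growth cannot be replaced by polynomial growth: for $s=1/2$ there are solutions of cubic and of quartic growth with non-convex coincidence set \cite{FY,Kit}.

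\subsection{Structure of the proofs}
We treat \eqref{eq:classical} as the case $s=1$ of \eqref{eq:thin}. In section \ref{sec:convex} we prove that $u$ is jointly convex in $(x,t)$. In section \ref{sec:existence} we construct solutions with quadric coincidence set and prescribed blow-down. The formula is modeled on Dirichlet's integral for the potential of an ellipsoid, and the topological step has its origin in \cite{DF}. If $u$ depends on time, convexity forces $\cC$ to recede at least linearly as $t\to-\infty$. A spectral gap then identifies $u$ (section \ref{sec:time}). Section \ref{sec:reduction} reduces the stationary problem to unbounded coincidence sets without lines.

In that remaining case $u$ minus its blow-down may grow linearly, like $r\log r$, or like a higher power, depending on $N$ and $s$. This variety of behaviors at infinity is the main difficulty in \cite{ESW,EFW}. Sections \ref{sec:linear}--\ref{sec:matching} treat all regimes at once and use no potential estimates. The problem linearized at infinity has at most $N+1$ modes of subquadratic growth, and translations and dilations generate all of them. By a degree argument we move $u$ so that, at one large but finite scale, these modes agree \emph{exactly} with those of a paraboloid solution. A compactness argument shows that the two solutions then coincide.

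Subharmonicity of the positive part of a difference of solutions is used as in \cite{ESW,EFW}. Comparison paraboloids depending on the scale, matched up to a linear error, appear in \cite{EFW} for $N=3$. Absorbing slow modes into a family of solutions is an idea of W.~Allard and F.~Almgren \cite{AA}, and the choice of scale in Proposition \ref{prop:key} is of the kind used by L.~Simon \cite{Simon}.

\section{Notation}

Fix $s\in(0,1]$ and put $d:=N+2-2s$. If $s<1$ we set
\[
\X:=\R^{N+1}\ni X=(x,y),\quad \mathrm dm:=|y|^{1-2s}\dx X,\quad L:=|y|^{2s-1}\operatorname{div}(|y|^{1-2s}\nabla\,\cdot\,),\quad f:=0,
\]
and \emph{all functions are even in $y$}. If $s=1$ we set $\X:=\R^N$, $X=x$, $\mathrm dm:=\mathrm dx$, $L:=\Delta$, $f:=1$, and $y$ is to be read as $0$. We identify $\Sigma:=\{y=0\}$ with $\R^N$ and write $x=(x',x_N)$.

Lebesgue and Sobolev spaces, averages and weak formulations refer to $m$, respectively $\mathrm dm\dx t$. We write $B_r\subset\X$ for the ball centered at $0$, and
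\[
Q_r:=B_r\times(-r^2,0),\qquad \|w\|_r^2:=\fint_{B_r}w^2,\qquad w_\pm:=\max\{\pm w,0\},\qquad u_r(X,t):=\frac{u(rX,r^2t)}{r^2}.
\]
By $\cP$ we denote the set of polynomials $P(X,t)$ of degree at most $2$, with $t$ counted twice, that satisfy $(L-\partial_t)P=f$. Such a polynomial is determined by its restriction to $\Sigma\times\R$.

\begin{defn}[Solutions]\label{def:solution}
A \emph{solution} is a continuous function $u$ on $\X\times(-\infty,T)$ with $\nabla u,\partial_tu\in L^2_\loc$ and $u\ge0$ on $\{y=0\}$, such that
\begin{equation}\label{eq:weak}
\iint(\zeta\,\partial_tu+\nabla u\cdot\nabla\zeta+f\zeta)\dx m\dx t=\int\zeta\dx\mu\qquad\text{for all }\zeta\in C_c^\infty,
\end{equation}
where $\mu=\mu_u\ge0$ is a Radon measure supported in $\cC:=\{y=0,\ u=0\}$. It has \emph{(at most) quadratic growth} if for each $t_0<T$ there is $C$ such that $|u|\le C(1+|X|^2+|t|)$ in $\{t\le t_0\}$.
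\end{defn}

For $s<1$ this is the usual meaning of \eqref{eq:thin}. Solutions of \eqref{eq:classical} satisfy the definition with $s=1$ and $\mu=\chi_\cC$, by $L^p$-theory. By mollification, \eqref{eq:weak} extends to continuous, compactly supported $\zeta$ with $\nabla\zeta\in L^2$. Rescalings $u_r$, rigid motions of $\Sigma$ and translations in time preserve the class of solutions. For stationary solutions we regard $\cC$ and $\mu$ as living on $\Sigma$.

\begin{defn}[Quadric solutions]\label{def:quadric}
Let $\cQ$ be the set of polynomials
\[
q(x,t)=\tfrac12x^TAx+b\cdot x+c-\kappa t,\qquad A=A^T\ge0,\quad\kappa\ge0,
\]
that are negative somewhere in $\R^N\times\R$. For $q\in\cQ$ and $\tau>0$ let
\[
q^\tau(X,t):=\min_{z\in\Sigma}\Big(q(z,t)+\frac{|X-z|^2}{2\tau}\Big),\qquad
\omega(\tau):=\frac{\tau^{s-1}e^{-\kappa\tau/2}}{\sqrt{\det(I+\tau A)}},
\]
and define
\begin{equation}\label{eq:U}
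U_q(X,t):=\frac12\int_0^\infty\Big(q^\tau(X,t)_+\,\omega(\tau)-\frac{y^2}{2}\,\tau^{s-2}\Big)\dx\tau .
\end{equation}
\end{defn}

One has $(U_q)_r=U_{q_r}$. The family $\{U_q\}$ is also invariant under rigid motions of $\Sigma$, translations in time, and the addition of $x$-variables on which nothing depends.

\section{Known results and reduction to quadratic growth}\label{sec:known}

\subsection{Known results}

\begin{prop}[Known properties]\label{prop:known}\mbox{}
\begin{enumerate}[(i)]
\item If $w\ge0$ is a subsolution of $\partial_t-L$ in $Q_{2r}$, then
\[
\sup_{Q_r}w^2+r^2\fint_{Q_r}|\nabla w|^2\le C\fint_{Q_{2r}}w^2 .
\]
\item If $w$ is a bounded continuous subsolution of $\partial_t-L$ in $\{t<0\}$, then $w(rX,r^2t)\to\sup w$ locally in measure in $\{t<0\}$ as $r\to\infty$. A non-negative solution of $Lw=0$ in a connected open set is positive or identically zero.
\item Solutions of $Lw=0$ are smooth, also across $\Sigma$, and satisfy interior estimates of every order. Entire solutions of polynomial growth are polynomials.
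\item Let $d>1$ and write $L=\partial_r^2+\frac{d-1}r\partial_r+r^{-2}L_S$. The eigenvalues of $-L_S$ on $\partial B_1$ are $k(k+d-2)$, $k=0,1,2,\dots$, with multiplicity $1$ for $k=0$ and $N$ for $k=1$. The fundamental solution $\Phi$ of $-L$ with pole at $0$ is a positive multiple of $|X|^{2-d}$, $-\log|X|$ or $-|X|^{2-d}$, according as $d>2$, $d=2$ or $d<2$.
\item If $u$ is a stationary solution, then $\nabla_xu$ is continuous. In particular it vanishes on $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
The weight is in the class $A_2$, so Moser's theory applies \cite{FKS,ChS,Sturm}. This gives (i) and the Harnack inequality. It also gives the weak Harnack inequality: for compact $D\subset\{t<0\}$ there are $\theta,\epsilon,C>0$ such that $\|v\|_{L^\theta(D)}\le C\inf_{Q_\epsilon}v$ for all supersolutions $v\ge0$ in $\{t<0\}$. Taking $v=\sup w-w(r\,\cdot,r^2\,\cdot)$ yields (ii). For (iii) and (iv) see \cite{CS,CSS,STV}. For (v) see \cite{CSS,FoS} if $s<1$ and \cite{PSU} if $s=1$.
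\end{proof}

\subsection{Reduction}
We shall prove the following more precise statement.

\begin{mainB}
Let $N\ge1$ and $s\in(0,1]$. Every solution with quadratic growth is either a stationary polynomial of degree at most $2$, or equal to $U_q$ for some $q\in\cQ$. Conversely, for each $q\in\cQ$ the function $U_q$ is a solution in $\X\times\R$ with quadratic growth and coincidence set $\{q\le0\}$.
\end{mainB}

This implies the Main Theorem, because by Lemma \ref{lem:growth} the solutions in (a) have quadratic growth. From now until the appendix, all solutions have quadratic growth. Translating in time, we assume $T>0$.

\section{Convexity in space and time}\label{sec:convex}

\begin{lem}[Differences of solutions]\label{lem:diff}
If $u$ is a solution and $v$ is a convex combination of solutions, then $(u-v)_+$ is a subsolution of $\partial_t-L$.
\end{lem}

\begin{proof}
Let $0\le\zeta\in C_c^\infty$ and test the equation of $w=u-v$ with $\zeta\min\{w_+/\epsilon,1\}$. This function vanishes on the support of $\mu_u$, so its integral against $\mu_u-\mu_v$ is non-positive. Drop the non-negative term containing $|\nabla w|^2$ and let $\epsilon\to0$.
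\end{proof}

\begin{lem}[Energy estimates]\label{lem:energy}
For each solution $u$ there is $C$ such that for all $r\ge1$
\[
\fint_{Q_r}\big(r^{-2}|\nabla u|^2+|\partial_tu|^2+|\nabla\nabla_xu|^2\big)\le C,\qquad\mu(Q_r)\le Cr^{d+2}.
\]
\end{lem}

\begin{proof}
The solutions $u_r$, $r\ge1$, are uniformly bounded on each $Q_R$. So it suffices to prove local estimates that depend only on a local bound for $|u|$. Let $\eta$ be a cut-off function in space-time. All integrals below are taken over $\{t<0\}$; this is justified by multiplying the test functions with approximations of $\chi_{\{t<0\}}$.

The test function $\eta^2u$ vanishes on $\cC$ and yields the bound on $\nabla u$. Next, for $h>0$ the quotient $D_hu:=(u-u(\cdot,\cdot-h))/h$ is non-positive on $\cC$, and $\nabla u\cdot\nabla D_hu\ge\frac12D_h|\nabla u|^2$. We test with $\eta^2D_hu$, sum by parts in $t$, discard the boundary term near $t=0$, which has the favorable sign, and let $h\to0$. The result is
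\[
\iint\eta^2|\partial_tu|^2\le\iint\Big(|\eta\,\partial_t\eta||\nabla u|^2+2|\eta\,\partial_tu||\nabla u||\nabla\eta|+\eta^2|\partial_tu|\Big),
\]
which bounds $\partial_tu$. The test function $\eta^2$ now bounds $\mu$. Finally, we apply Proposition \ref{prop:known}(i) to the subsolutions $(u(\cdot+he,\cdot)-u)_\pm/h$, $e\in\Sigma$, and let $h\to0$ to bound $\nabla\nabla_xu$.
\end{proof}

Consequently $u_r\to u_\infty$ along some sequence $r\to\infty$, weakly in $H^1(Q_R)$ and strongly in $L^2(Q_R)$ for every $R$. We fix such a \emph{blow-down} $u_\infty$. Its trace on $\Sigma\times(-\infty,0)$ is non-negative.

\begin{prop}[Convexity]\label{prop:convex}
Let $u$ be a solution.
\begin{enumerate}[(i)]
\item For each $y$, the function $u$ is convex in $(x,t)\in\R^N\times(-\infty,0]$.
\item If $u$ is not stationary in $\{t\le0\}$, then $\partial_tu_\infty$ is a negative constant, and there is $C$ such that
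\begin{equation}\label{eq:recede}
\cC\cap\{t\le0\}\subset\{|t|\le C(1+|x|)\}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(i) Fix $e\in\Sigma$ and $h\ge0$, and let
\[
g(X,t):=u(X,t)-2u(X-e,t-h)+u(X-2e,t-2h).
\]
This is a second difference in $x$ plus first differences in $t$. By Lemma \ref{lem:energy}, $\fint_{Q_r}g^2$ is bounded for $r\ge1$. By Lemma \ref{lem:diff}, $g_-$ is a subsolution, so $M:=\sup_{t<0}g_-$ is finite by Proposition \ref{prop:known}(i). Moving the differences onto a test function we see that $g(rX,r^2t)\to\partial_{ee}u_\infty$ in distributions, along our sequence.

Suppose that $M>0$. Then $g(rX,r^2t)\to-M$ locally in measure by Proposition \ref{prop:known}(ii). Together with the $L^2$-bound this gives $\partial_{ee}u_\infty\equiv-M$. Hence
\[
2u_\infty=u_\infty(\cdot+\sigma e,\cdot)+u_\infty(\cdot-\sigma e,\cdot)+M\sigma^2\qquad\text{for all }\sigma\in\R .
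\]
The trace of $u_\infty$ is then at least $M\sigma^2/2$ for every $\sigma$, which is absurd. So $g\ge0$.

(ii) Choose $h>0$ such that $g:=u-u(\cdot,\cdot-h)\not\equiv0$ in $\{t<0\}$. As before, $g_+$ and $g_-$ are bounded subsolutions. One of them has a positive supremum, and $g(rX,r^2t)\to h\,\partial_tu_\infty$. Thus $\partial_tu_\infty$ is a non-zero constant. It is negative, since the trace of $u_\infty$ is non-negative for all $t<0$.

If $\cC\cap\{t\le0\}$ is empty there is nothing more to prove. Otherwise let $(x^0,t_0)$ be one of its points. If $u(x^0,t)=0$ for all $t<t_0$, then by convexity $u$ is non-decreasing in $t$ on all of $\Sigma\times(-\infty,0]$. This contradicts $\partial_tu_\infty<0$. So $(x^0,t_1)\notin\cC$ for some $t_1<t_0$. A hyperplane strictly separating $(x^0,t_1)$ from the closed convex set $\cC\cap\{t\le0\}$ is the graph of an affine function of $x$, and the set lies above it. This is \eqref{eq:recede}.
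\end{proof}

The function $G(X,t):=|t|^{-d/2}e^{-|X|^2/(4|t|)}$ solves $(\partial_t+L)G=0$ in $\{t<0\}$.

\begin{lem}[Forward uniqueness]\label{lem:gauss}
Let $u,v$ be solutions, $w=u-v$ and $J(t):=\int w^2G\dx m$. Then $J$ is locally absolutely continuous in $(-\infty,0)$ and
\begin{equation}\label{eq:gauss}
J'(t)\le-2\int|\nabla w|^2G\dx m .
\end{equation}
In particular, two solutions that agree at one time agree at all later times.
\end{lem}

\begin{proof}
We have $w\,(\mu_u-\mu_v)\le0$. Test the equation of $w$ with $2wG$ times a non-negative function of $t$, and use $\int\nabla w^2\cdot\nabla G\dx m=\int w^2\partial_tG\dx m$. Cut-offs in space can be removed by Lemma \ref{lem:energy}. For the last claim, move the origin of time to an arbitrary $t_0<T$.
\end{proof}

It is therefore enough to identify $u$ in $\{t\le0\}$.

\section{Existence of suitable quadric solutions}\label{sec:existence}

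With $M_\tau:=(I+\tau A)^{-1}$ one computes
\begin{equation}\label{eq:qtau}
q^\tau=\tfrac12x^TAM_\tau x+b^TM_\tau x-\tfrac\tau2\,b^TM_\tau b+c-\kappa t+\frac{y^2}{2\tau},
\end{equation}
and
\[
\partial_\tau q^\tau=-\tfrac12|\nabla q^\tau|^2,\qquad(L-\partial_t)q^\tau=\tr(AM_\tau)+\kappa+\frac{2-2s}\tau=-\frac{2\omega'}\omega .
\]
Hence, for every smooth $g:\R\to\R$,
\begin{equation}\label{eq:identity}
\omega\,(L-\partial_t)\,g(q^\tau)=-2\,\partial_\tau\big(g'(q^\tau)\,\omega\big).
\end{equation}
If $s=1$, $A=0$ and $\kappa=0$, then \eqref{eq:U} gives $U_q=\frac12\dist(\cdot,\{q\le0\})^2$, which is a half-space solution or zero. We call this the \emph{flat case}.

\begin{thm}[Quadric solutions]\label{thm:existence}
For each $q\in\cQ$, the function $U_q$ is a solution in $\X\times\R$ with quadratic growth and coincidence set $\{q\le0\}$. For $s=1$ it solves \eqref{eq:classical}. Except in the flat case, $(U_q)_r$ converges in $\{t\le0\}$, as $r\to\infty$, to the polynomial in $\cP$ whose restriction to $\Sigma\times\R$ is $\frac12x^T\bar Ax-\bar\kappa t$, where
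\begin{equation}\label{eq:bar}
\bar A:=\frac12\int_0^\infty AM_\tau\,\omega\dx\tau,\qquad\bar\kappa:=\frac12\int_0^\infty\kappa\,\omega\dx\tau .
\end{equation}
\end{thm}

\begin{proof}
We may exclude the flat case. All estimates are locally uniform in $(X,t)$.
\step1{Convergence and growth.}
For $\tau\le1$ we have $|q^\tau_+-y^2/(2\tau)|\le C$ and $|\omega-\tau^{s-1}|\le C\tau^s$. So the integrand in \eqref{eq:U} is $O(\tau^{s-1})$. On $\{\tau\ge1\}$ the term $y^2\tau^{s-2}$, present only if $s<1$, is integrable. If $\kappa>0$, then $\omega$ decays exponentially. If $\kappa=0$, choose $z$ with $q(z)<0$. Then $q^\tau\le q(z)+|X-z|^2/(2\tau)$, so $q^\tau_+\le C/\tau$ and $q^\tau<0$ for large $\tau$. Moreover $\omega/\tau$ is integrable at infinity, since $s<1$ or $A\neq0$.

These integrable majorants can be chosen uniformly for the polynomials $q_r$, $r\ge1$. Thus $U_q$ is continuous and has quadratic growth. By dominated convergence, $(U_q)_r=U_{q_r}$ converges to the integral \eqref{eq:U} with $b=0$ and $c=0$. For $t\le0$ the positive part can be omitted from that integral. The limit is therefore a polynomial with the stated restriction.

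The derivatives $\nabla_xU_q$ and $\partial_tU_q$ are locally bounded. If $s<1$, then $q^\tau>0$ for $\tau<y^2/C$, and therefore
\[
|\partial_yU_q|\le|y|\int_0^\infty\big|\chi_{\{q^\tau>0\}}\omega-\tau^{s-1}\big|\frac{\mathrm d\tau}\tau\le C|y|^{2s-1}\in L^2_\loc(m).
\]
On $\Sigma$ we have $q^\tau\nearrow q$ as $\tau\searrow0$. So $U_q\ge0$ there, with equality exactly on $\{q\le0\}$.
\step2{The equation.}
Let $U^\epsilon$ be the integral \eqref{eq:U} taken over $(\epsilon,\infty)$. Integrate \eqref{eq:identity} in $\tau$, and let $g$ tend to the positive part with $g'\to\chi_{(0,\infty)}$ pointwise and boundedly. By Step 1 there is no contribution from $\tau=\infty$. Since $Ly^2=4-4s$, we obtain
\[
(L-\partial_t)U^\epsilon=\omega(\epsilon)\chi_{\{q^\epsilon>0\}}-(1-f)\epsilon^{s-1}=f+O(\epsilon^s)-\omega(\epsilon)\chi_{\{q^\epsilon\le0\}} .
\]
As $\epsilon\searrow0$, the closed sets $\{q^\epsilon\le0\}$ decrease to $\{y=0,\ q\le0\}$. So \eqref{eq:weak} holds with a non-negative measure supported in that set, and for $s=1$ this measure is $\chi_{\{q\le0\}}$. The same computation with $g$ equal to the identity shows that the limit polynomial of Step 1 belongs to $\cP$.
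\end{proof}

\begin{lem}[Prescribing the blow-down]\label{lem:onto}
Let $p\in\cP$ have the restriction $\frac12x^TBx-\beta t$ to $\Sigma\times\R$, where $B\ge0$ and $\beta\ge0$. Then there are $A\ge0$ and $\kappa\ge0$ with $\bar A=B$ and $\bar\kappa=\beta$. Moreover $\ker A=\ker B$, and $\kappa>0$ if and only if $\beta>0$.
\end{lem}

\begin{proof}
If $(B,\beta)=0$, take $(A,\kappa)=0$. Otherwise let $B$ be diagonal, and consider $A=\operatorname{diag}(a_1,\dots,a_N)$ with $(a_1,\dots,a_N,\kappa)$ in the standard simplex. There
\[
\frac{a_i}{1+\tau a_i}\le\frac1{1+\tau},\qquad\kappa e^{-\kappa\tau/4}\le\frac4{1+\tau},\qquad e^{\kappa\tau/2}\det(I+\tau A)\ge1+\frac\tau2 .
\]
So the integrands in \eqref{eq:bar} are bounded by $C\tau^{s-1}(1+\tau)^{-3/2}$, and $(\bar A,\bar\kappa)$ is continuous on the simplex. Each of its components vanishes exactly when the corresponding component of $(A,\kappa)$ does. Hence $(\bar A,\bar\kappa)/(\tr\bar A+\bar\kappa)$ is a continuous map of the simplex that sends every face into itself. On the boundary it is linearly homotopic to the identity, so it has degree one and is onto.

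If $s=1$, then $\tr\bar A+\bar\kappa=1=\tr B+\beta$ and we are done. If $s<1$, multiplying $(A,\kappa)$ by $\lambda>0$ multiplies $(\bar A,\bar\kappa)$ by $\lambda^{1-s}$, which fixes the remaining factor.
\end{proof}

\section{Solutions that depend on time}\label{sec:time}

\begin{prop}[The time-dependent case]\label{prop:time}
If the solution $u$ is not stationary in $\{t\le0\}$, then $u=U_q$ for some $q\in\cQ$ with $\kappa>0$.
\end{prop}

\begin{proof}
The space $L^2(G(\cdot,-1)\dx m)$ has an orthonormal basis $(Y_j)$ consisting of products of Hermite polynomials in $x$ and Laguerre polynomials in $y^2$. If $k_j$ is the degree of $Y_j$, then $(L-\frac12X\cdot\nabla)Y_j=-\frac{k_j}2Y_j$. Put $Y_j(X,t):=|t|^{k_j/2}Y_j(X/\sqrt{|t|})$ for $t<0$. This is a polynomial annihilated by $\partial_t-L$, while $Y_j^*:=|t|^{-k_j}Y_jG$ is annihilated by $\partial_t+L$. With $c_j[v](t):=\int vY_j^*\dx m$ we have
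\begin{equation}\label{eq:parseval}
\int v^2G\dx m=\sum_j|t|^{k_j}c_j[v]^2,\qquad2\int|\nabla v|^2G\dx m=\sum_jk_j|t|^{k_j-1}c_j[v]^2 .
\end{equation}
Below, $\sigma>0$ denotes a small constant that may change from line to line.
\step1{Expansion at $t=-\infty$.}
Testing \eqref{eq:weak} with $Y_j^*$ gives
\[
c_j[u+ft](t_2)-c_j[u+ft](t_1)=\int_{\{t_1<t<t_2\}}Y_j^*\dx\mu .
\]
By \eqref{eq:recede}, $G\le Ce^{-\sigma(|x|+|t|)}$ on $\cC\cap\{t\le-1\}$. By Lemma \ref{lem:energy}, $\mu$ has polynomial growth. Hence $c_j[u+ft]$ converges exponentially fast to a limit $c_j^\infty$ as $t\to-\infty$. Quadratic growth and \eqref{eq:parseval} give $c_j^\infty=0$ when $k_j>2$. So $P:=\sum_jc_j^\infty Y_j-ft$ belongs to $\cP$, and
\begin{equation}\label{eq:exp}
|c_j[u-P](t)|\le C_je^{-\sigma|t|}\qquad\text{for all }j\text{ and }t\le-1 .
\end{equation}
It follows that $c_j[(u-P)_r](t)=r^{k_j-2}c_j[u-P](r^2t)\to0$ as $r\to\infty$. Thus $u_\infty$ is the part of $P$ of degree $2$. Its restriction to $\Sigma\times\R$ is $\frac12x^TBx-\beta t$, with $B\ge0$ and $\beta>0$ by Proposition \ref{prop:convex}.
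\step2{Choice of $q$.}
Take $A$ and $\kappa>0$ from Lemma \ref{lem:onto}. Then $q\in\cQ$ for all $b$ and $c$. Let $P_q$ be the integral \eqref{eq:U} with $q^\tau$ in place of $q^\tau_+$. As in the proof of Theorem \ref{thm:existence}, $P_q\in\cP$, and its part of degree $2$ is $u_\infty$. By \eqref{eq:qtau} its linear part is $\frac12b^T(\int_0^\infty M_\tau\omega\dx\tau)x$, where the matrix is positive definite. Its constant term is a non-constant affine function of $c$. So we can choose first $b$ and then $c$ such that $P_q=P$.

By the definition of $q^\tau$ we have $q^\tau\ge b\cdot x+c-\kappa t-\tau|b|^2/2$. Fix $\epsilon>0$ with $2\epsilon|b|^2<\kappa$. Using $q^\tau_-\le\epsilon^{-1}e^{-\epsilon q^\tau}$ we find
\[
0\le U_q-P=\frac12\int_0^\infty q^\tau_-\,\omega\dx\tau\le Ce^{\epsilon(\kappa t-b\cdot x)},\qquad
\int(U_q-P)^2G\dx m\le Ce^{(4\epsilon^2|b|^2-2\epsilon\kappa)|t|}.
\]
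Therefore \eqref{eq:exp} also holds with $w:=u-U_q$ in place of $u-P$.
\step3{Conclusion.}
Let $J=\int w^2G\dx m$. Only finitely many $j$ have $k_j\le2$, so \eqref{eq:gauss} and \eqref{eq:parseval} give
\[
J'\le-\frac3{|t|}J+Ce^{-\sigma|t|},\qquad\text{hence}\qquad(|t|^{-3}J)'\le Ce^{-\sigma|t|}\quad\text{for }t\le-1 .
\]
Since $J\le Ct^2$, integration from $-\infty$ yields $J\le C|t|^3e^{-\sigma|t|}$. Thus $J$ is non-negative, non-increasing, and tends to $0$ as $t\to-\infty$. So $J\equiv0$, and Lemma \ref{lem:gauss} gives $u=U_q$ for all $t<T$.
\end{proof}

\section{Stationary solutions and reduction to the paraboloid case}\label{sec:reduction}

Let now $u$ be stationary and not a polynomial. Then $\mu\ne0$ by Proposition \ref{prop:known}(iii), and $\cC\subset\Sigma$ is non-empty, closed and convex. We denote its recession cone by
\[
\Gamma:=\{e\in\Sigma:\ \cC+e\subset\cC\}.
\]

\begin{lem}[Monotonicity]\label{lem:monotone}
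If $e\in\Gamma$, then $\partial_eu\le0$ in $\X$.
\end{lem}

\begin{proof}
If $s<1$, convexity in $x$ gives $\partial_y(|y|^{1-2s}\partial_yu)=-\mu-|y|^{1-2s}\Delta_xu\le0$. As $|y|^{1-2s}\partial_yu$ is odd in $y$, it is non-positive for $y>0$. So $u(x,y)\le u(x,0)$, which is trivial for $s=1$. Hence the convex function $u(\cdot,y)$ is bounded above on a ray of direction $e$. It is therefore non-increasing in that direction.
\end{proof}

In particular, $u$ is constant in the direction of each line contained in $\cC$. We remove these variables, and may assume that $\cC$ contains no line. Two cases are then elementary.

If no $x$-variable is left, then $s<1$ and $u=-k|y|^{2s}$ with $k>0$. For $q\equiv-1$ the solution $U_q$ has the same form, since the integrand in \eqref{eq:U} is negative for $y\ne0$. Rescaling produces every $k>0$.

If $N=s=1$, then $u=\frac12\dist(\cdot,\cC)^2$ is determined by the non-degenerate interval $\cC$. This interval is $\{q\le0\}$ for some $q\in\cQ$, so $u=U_q$.

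From now on $N\ge1$ and $(N,s)\ne(1,1)$. Thus $d>1$ and $\dim\X\ge2$.

\begin{prop}[Compact coincidence sets]\label{prop:compact}
If $\cC$ is compact, then $u=U_q$ for some $q\in\cQ$.
\end{prop}

\begin{proof}
We compare potentials, in the spirit of \cite{DF,FS,EY}. By Proposition \ref{prop:known}(iii) and (iv), $u=P+\Phi*\mu$ with a stationary $P\in\cP$, and $\Phi*\mu=o(|X|)$. The quadratic part $p$ of $P$ is non-negative on $\Sigma$.

Suppose that $p(e)=0$ for some $e\in\Sigma\setminus\{0\}$, and let $x^0\in\cC$. Then $u(x^0+\tau e)=k\tau+o(|\tau|)$ as $|\tau|\to\infty$, and $k=0$ because $u\ge0$ on $\Sigma$. A sublinear convex function is constant, so $\cC$ would contain a line. Hence $p$ is positive definite on $\Sigma$, and after a translation $P=p+c_0$.

By Lemma \ref{lem:onto} there is $A>0$ such that $U:=U_q$, $q=\frac12x^TAx-1$, has the blow-down $p$. By symmetry, $U=p+c_1+\Phi*\mu_U$. Here $\mu_U\ne0$, since $U$ vanishes on an open subset of $\Sigma$.

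If $d>2$, evaluation on the coincidence sets shows that $c_0,c_1<0$. We rescale $U$ so that $c_1=c_0$. The subsolution $|u-U|$ then tends to $0$ at infinity, so it vanishes.

If $1<d\le2$, we rescale $U$ so that $\mu_U$ and $\mu$ have the same mass. Then $|u-U|$ is a bounded subsolution. As $m(B_r)\le Cr^2$ for $r\ge1$, the Caccioppoli inequality with a logarithmic cut-off shows that it is constant. Both $u$ and $U$ have minimum $0$ on $\Sigma$, so $u=U$.
\end{proof}

In view of Theorem \ref{thm:existence} and Propositions \ref{prop:time} and \ref{prop:compact}, Main Theorem* is reduced to the following statement.

\begin{mainC}
Let $(N,s)\neq(1,1)$ and let $u$ be a stationary solution whose coincidence set is unbounded and contains no line. Then, after a rigid motion and a rescaling, $u=U_q$ with $q=\frac12x'^TA'x'-x_N$ for a positive definite $A'\in\R^{(N-1)\times(N-1)}$.
\end{mainC}

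\section{The linearized problem at infinity}\label{sec:linear}

In this section $\Gamma\subset\Sigma$ is a closed convex cone, different from $\{0\}$ and containing no line. The set $\X\setminus\Gamma$ is connected.

We say that $w\in H^1_\loc(\X)$ \emph{vanishes weakly} on a closed set $F$ if $\eta w\in H_0^1(\X\setminus F)$ for all $\eta\in C_c^\infty(\X)$. This property is preserved under weak convergence. It holds if $w$ is continuous and zero on $F$. It is void if $F$ has capacity zero, but we shall not have to distinguish that case. Let $\cH$ be the space of locally bounded $w\in H^1_\loc(\X)$ that vanish weakly on $\Gamma$ and solve $Lw=0$ in $\X\setminus\Gamma$.

Let $0\le\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-L_S$ in $H^1_0(\partial B_1\setminus\Gamma)$, with orthogonal eigenfunctions $\theta_j$. Let $\alpha_j$ be the larger root of $\alpha(\alpha+d-2)=\lambda_j$, and put $\phi_j:=|X|^{\alpha_j}\theta_j(X/|X|)$, normalized by $\|\phi_j\|_1=1$. We choose $\phi_1\ge0$, so that $\phi_1>0$ in $\X\setminus\Gamma$. Finally, let
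\[
E_\gamma:=\operatorname{span}\{\phi_j:\ \alpha_j<\gamma\}.
\]

\begin{lem}[Homogeneous solutions]\label{lem:spectrum}\mbox{}
\begin{enumerate}[(i)]
\item $0\le\alpha_1<1\le\alpha_2$ and $\alpha_{N+2}\ge2$.
\item Each $w\in\cH$ has an expansion $w=\sum_jc_j\phi_j$, and $\|w\|_\rho^2=\sum_jc_j^2\rho^{2\alpha_j}$ for all $\rho>0$.
\item The non-negative elements of $E_\gamma$ are multiples of $\phi_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the min-max principle, $\lambda_j$ is at least the $j$-th eigenvalue of the whole sphere. So Proposition \ref{prop:known}(iv) gives $\alpha_2\ge1$ and $\alpha_{N+2}\ge2$. Choose $\nu\in\Sigma$ with $\nu\cdot x>0$ on $\Gamma\setminus\{0\}$. The function $(\nu\cdot x)_-$ belongs to $H^1_0(\partial B_1\setminus\Gamma)$ and has Rayleigh quotient $d-1$. It has zeros outside $\Gamma$, so it is not a first eigenfunction. Hence $\lambda_1<d-1$, that is, $\alpha_1<1$.

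(ii) The coefficient of $\theta_j$ in $w(r\,\cdot)$ solves $c''+\frac{d-1}rc'=\lambda_jr^{-2}c$ and is bounded near $r=0$. If $\lambda_j>0$ or $d\ge2$, the only such functions are the multiples of $r^{\alpha_j}$. If $d<2$, then $\partial B_1$ is a circle, on which $H^1$-functions are continuous; so $\lambda_1>0$ in that case.

(iii) The homogeneous part of highest degree is non-negative and not zero. It is therefore not orthogonal to $\theta_1$ on the sphere, so its degree is $\alpha_1$.
\end{proof}

\begin{defn}[Admissible sequences]
A sequence of continuous functions $w_k\in H^1_\loc(\X)$ is \emph{admissible} if $(w_k)_+$ and $(w_k)_-$ are subsolutions and
\[
(w_k)_\pm=0\text{ on }K_k^\pm,\qquad Lw_k=0\text{ in }\X\setminus(K_k^+\cup K_k^-).
\]
Here $K_k^\pm=K^\pm/r_k^\pm+\xi_k^\pm$, where $r_k^\pm\to\infty$, $\Sigma\ni\xi_k^\pm\to0$, and $K^\pm\subset\Sigma$ are closed convex sets that contain $0$ and have recession cone $\Gamma$.
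\end{defn}

In the next proposition the growth assumption is not required to be uniform in $k$.

\begin{prop}[Slow modes dominate]\label{prop:key}
Let $\gamma>0$ be different from all $\alpha_j$. Let $(w_k)$ be admissible, and suppose for each $k$ that $w_k\not\equiv0$ and $\|w_k\|_\rho=o(\rho^\gamma)$ as $\rho\to\infty$. Then, along a subsequence, $\|w_k\|_1>0$ and
\[
\frac{w_k}{\|w_k\|_1}\to w\in E_\gamma\setminus\{0\}\qquad\text{in }L^2_\loc(\X)\text{ and in }C^2_\loc(\X\setminus\Gamma).
\]
\end{prop}

\begin{proof}
Let $\rho_k$ maximize $\rho^{-\gamma}\|w_k\|_\rho$ over $[1,\infty)$, and put $\tilde w_k:=w_k(\rho_k\,\cdot)/\|w_k\|_{\rho_k}$. As $\rho_k\ge1$, this sequence is again admissible; we keep the notation $K_k^\pm,\xi_k^\pm$ for its data. It satisfies
\[
\|\tilde w_k\|_1=1,\qquad\|\tilde w_k\|_\rho\le\rho^\gamma\quad\text{for }\rho\ge1/\rho_k .
\]
By Proposition \ref{prop:known}(i) it is bounded in $L^\infty_\loc\cap H^1_\loc$. So a subsequence converges to some $\tilde w$, weakly in $H^1_\loc$ and strongly in $L^2_\loc$, and $\|\tilde w\|_1=1$.

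A compact subset of $\X\setminus\Gamma$ does not meet $K_k^\pm$ for large $k$. Hence $L\tilde w=0$ outside $\Gamma$, and the convergence is smooth there. Since $\Gamma+\xi_k^\pm\subset K_k^\pm$, the functions $(\tilde w_k)_\pm(\cdot+\xi_k^\pm)$ vanish on $\Gamma$. They converge weakly to $\tilde w_\pm$, so $\tilde w\in\cH$. By Lemma \ref{lem:spectrum}(ii) and the bound for $\rho\ge1$, we get $\tilde w\in E_\gamma$.

If $\rho_k\to\infty$ along a further subsequence, then $\|\tilde w\|_\rho\le\rho^\gamma$ for all small $\rho$ as well. This is impossible for a non-zero element of $E_\gamma$. So we may assume that $\rho_k\to\rho_\infty<\infty$. Since $\|\tilde w\|_{1/\rho_\infty}>0$, the claim follows by scaling back.
\end{proof}

\section{The asymptotic expansion of $u$}\label{sec:expansion}

Let $u$ be as in Main Theorem**, with $0\in\cC$. Its recession cone $\Gamma$ satisfies the assumptions of section \ref{sec:linear}. We write $\alpha:=\alpha_1\in[0,1)$.

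\begin{lem}[Growth of the monotone derivative]\label{lem:h}
Let $e\in\Gamma\setminus\{0\}$, $h:=-\partial_eu$ and $H(r):=\|h\|_r$. Then, as $r\to\infty$:
\begin{enumerate}[(i)]
\item $h^r:=h(r\,\cdot)/H(r)\to\phi_1$ in $L^2_\loc(\X)$ and in $C^2_\loc(\X\setminus\Gamma)$.
\item $H(\lambda r)/H(r)\to\lambda^\alpha$ locally uniformly in $\lambda>0$, and $H(r)=r^{\alpha+o(1)}$. For each $\gamma>\alpha$ there is $C$ such that $H(\lambda r)\le C\lambda^\gamma H(r)$ for all $\lambda\ge1$ and $r\ge C$.
\item If $e'\in\Sigma$ and $\|\partial_{e'}u\|_r\le r^{\alpha+o(1)}$, then $e'\in\R e$. In particular, $\Gamma$ is a ray.
\end{enumerate}
\end{lem}

\begin{proof}
Every derivative of $u$ in a direction of $\Sigma$ is continuous, belongs to $H^1_\loc$, vanishes on $\cC$, and is annihilated by $L$ outside $\cC$. Its positive and negative parts are subsolutions, by Lemma \ref{lem:diff} applied to difference quotients. So $(\partial_{e_k}u)(r_k\,\cdot)$ is admissible whenever $e_k\in\Sigma$ and $r_k\to\infty$.

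We have $h\ge0$ by Lemma \ref{lem:monotone}, and $h\not\equiv0$ because $\cC$ contains no line. Also $H(r)\le Cr$ for $r\ge1$ by Lemma \ref{lem:energy}. Thus Proposition \ref{prop:key} applies with some $\gamma>1$ along every sequence $r_k\to\infty$. By Lemma \ref{lem:spectrum}(iii) the limit is $\phi_1$. This proves (i) and the first claim of (ii). The rest of (ii) follows by iterating over dyadic scales.

For (iii), take $\gamma\in(\alpha,1)$, so that $E_\gamma=\R\phi_1$. By (i), for large $k$ there is $c_k\in\R$ such that $w_k:=(\partial_{e'+c_ke}u)(k\,\cdot)$ is orthogonal to $\phi_1$ in $L^2(B_1)$. This is compatible with Proposition \ref{prop:key} only if $w_k\equiv0$ for some $k$. As $\cC$ contains no line, $e'+c_ke=0$. By (ii), this applies to every $e'\in\Gamma$.
\end{proof}

After a rotation, $\Gamma=[0,\infty)e^N$. Then $\cC\cap\{x_N\le0\}$ is compact, so after a translation
\begin{equation}\label{eq:normal}
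\Gamma=[0,\infty)e^N,\qquad0\in\cC\subset\{x_N\ge0\}.
\end{equation}
Now $\alpha$ and $\phi_1$ depend only on $N$ and $s$. We take $e=e^N$ in Lemma \ref{lem:h} and set
\[
\delta_r:=H(r)/r=r^{\alpha-1+o(1)}.
\]
For large $r$ this is a positive continuous function, and it tends to $0$.

\begin{prop}[The first two terms at infinity]\label{prop:expansion}
There is $\psi\in L^2_\loc(\X)$ with $\partial_N\psi=-\phi_1$, depending only on $N$ and $s$, such that the following holds for every $u$ as in Main Theorem** that satisfies \eqref{eq:normal}.
\begin{enumerate}[(i)]
\item There is $p\in\cP$ with $p|_\Sigma=\frac12x'^TB'x'$, $B'$ positive definite, such that $\|u-p\|_r\le r^{1+\alpha+o(1)}$. (If $N=1$, then $p=0$.)
\item There are $z_r\in\Sigma$, continuous in $r$ and tending to $0$, such that $\hat u_r:=u_r(\cdot+z_r)$ satisfies
\[
\frac{\hat u_r-p}{\delta_r}\to\psi\qquad\text{in }L^2_\loc(\X)\text{ as }r\to\infty .
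\]
\end{enumerate}
\end{prop}

\begin{proof}\mbox{}
\step1{The quadratic term.}
In $\Omega:=\{x_N<0\}\subset\X$ we have $Lu=f$ and $Lh=0$. Fix $\gamma\in(\alpha,1)$ and a compact set $D\subset\Omega$. For $X\in D$ and $\tau\ge0$, the points $(X-\tau e^N)/(1+\tau)$ stay in a compact subset of $\Omega$. So interior estimates and Lemma \ref{lem:h}(ii) give, for large $r$,
\begin{equation}\label{eq:dom}
|D^2h^r(X-\tau e^N)|\le C(1+\tau)^{\gamma-2}.
\end{equation}
In the same way $|\nabla h(X-\tau e^N)|\le C(1+\tau)^{\gamma-1}$ and, by quadratic growth, $|D^3u(X-\tau e^N)|\le C(1+\tau)^{-1}$.

The $\tau$-derivative of $D^2u(X-\tau e^N)$ is $D^2h(X-\tau e^N)$, which is integrable by \eqref{eq:dom}. Hence $D^2u(X-\tau e^N)$ converges as $\tau\to\infty$. By the other two bounds, the limit annihilates $e^N$ and does not depend on $X$. Let $p$ be the quadratic form with this Hessian. Taking $X\in\Sigma$, we see that $p$ is even in $y$, convex in $x$, and satisfies $Lp=f$. So $p$ is a solution independent of $x_N$, and
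\begin{equation}\label{eq:hess}
D^2(u-p)(X)=-\int_0^\infty D^2h(X-\tau e^N)\dx\tau\qquad\text{in }\Omega .
\end{equation}
\step2{The second term.}
Let $\ell_r:=\nabla_{x'}u(-re^N)$. Since $|\nabla h(-re^N)|\le CH(2r)/r$, integration gives $|\ell_r|\le r^{\alpha+o(1)}$. Define $v^r$ by
\begin{equation}\label{eq:vr}
u_r=p+r^{-1}\ell_r\cdot x'+\delta_rv^r .
\end{equation}
Then $\partial_Nv^r=-h^r$ in $\X$. Using $u(0)=0$ and \eqref{eq:hess} we also get
\begin{gather*}
v^r(-e^N)=\int_0^1h^r(-\tau e^N)\dx\tau,\qquad\nabla v^r(-e^N)=-h^r(-e^N)\,e^N,\\
D^2v^r(X)=-\int_0^\infty D^2h^r(X-\tau e^N)\dx\tau\qquad\text{for }X\in\Omega .
\end{gather*}
The subsolutions $h^r$ are uniformly bounded in $B_1$. So by Lemma \ref{lem:h}(i), \eqref{eq:dom} and dominated convergence, the three right-hand sides converge to the same expressions with $\phi_1$ in place of $h^r$, the last one locally uniformly. Hence $v^r$ converges locally uniformly in $\Omega$ to a function determined by $\phi_1$. For every $R>0$,
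\[
v^r=v^r(\cdot-Re^N)-\int_0^Rh^r(\cdot-\tau e^N)\dx\tau .
\]
Therefore $v^r\to\psi$ in $L^2_\loc(\X)$, where $\psi$ is determined by $\phi_1$ and $\partial_N\psi=-\phi_1$. Now \eqref{eq:vr} gives $\|u-p\|_r\le r^{1+\alpha+o(1)}$.
\step3{Non-degeneracy and recentering.}
Let $e'\in\Sigma$ with $p(e')=0$. Then $\partial_{e'}p\equiv0$. Proposition \ref{prop:known}(i), applied to the subsolutions $(u-p)_\pm$, gives $\|\partial_{e'}u\|_r\le r^{\alpha+o(1)}$. By Lemma \ref{lem:h}(iii), $e'\in\R e^N$. This completes the proof of (i).

Put $z_r:=(-r^{-1}B'^{-1}\ell_r,0)$. By \eqref{eq:vr},
\[
\hat u_r=p-p(z_r)+\delta_rv^r(\cdot+z_r).
\]
Since $\alpha<1$, we have $z_r\to0$ and $p(z_r)\le r^{2\alpha-2+o(1)}=o(\delta_r)$. This proves (ii).
\end{proof}

\section{Proof of Main Theorem** via exact matching at a finite scale}\label{sec:matching}

We assume \eqref{eq:normal} and keep the notation of section \ref{sec:expansion}.

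\step1{Choice of a comparison solution.}
By Lemma \ref{lem:onto} and Proposition \ref{prop:expansion}(i), there is a positive definite $A'$ such that $U:=U_q$, $q=\frac12x'^TA'x'-x_N$, has the same blow-down $p$ as $u$. The solution $U$ satisfies the hypotheses of Main Theorem** and \eqref{eq:normal}. So Proposition \ref{prop:expansion} applies to $U$, with the same $p$ and $\psi$ and with its own amplitude $\delta^U_r$. Both amplitudes are continuous, positive and tend to $0$. Thus for large $r$ there is $R(r)$, tending to infinity with $r$, such that $\delta^U_{R(r)}=\delta_r$. The solutions $V^r:=\hat U_{R(r)}$ satisfy
\begin{equation}\label{eq:V}
\frac{V^r-p}{\delta_r}\to\psi\qquad\text{in }L^2_\loc(\X).
\end{equation}

\step2{Translations and dilations generate all slow modes.}
Fix $\gamma\in(1+\alpha,2)$ different from all $\alpha_j$. We claim that
\begin{equation}\label{eq:basis}
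\psi,\ \partial_1p,\ \dots,\ \partial_{N-1}p,\ \phi_1\quad\text{form a basis of }E_\gamma .
\end{equation}
For $r_k\to\infty$ the sequence $\hat u_{r_k}-p$ is admissible, with $K^+=\cC$ and $K^-=\Gamma$. By Proposition \ref{prop:expansion}(i), each of its terms satisfies the growth assumption of Proposition \ref{prop:key}. As $\psi\ne0$ in $B_1$, it follows that $\psi\in E_\gamma$. The functions $\partial_ip$ are linear in $x'$ and vanish on $\Gamma$. They belong to $\cH$, and hence to $E_\gamma$.

Suppose that $c_0\psi+\xi'\cdot\nabla_{x'}p+c_1\phi_1=0$. Differentiating in $x_N$ gives $c_0\phi_1=c_1\partial_N\phi_1$. The two sides have different homogeneities, so $c_0=0$. Then $c_1=0$ because $\alpha\ne1$, and $\xi'=0$ because $B'$ is invertible. Finally $\dim E_\gamma\le N+1$ by Lemma \ref{lem:spectrum}(i). This proves \eqref{eq:basis}.

\step3{Matching.}
Let $\Pi$ be the orthogonal projection of $L^2(B_1)$ onto $E_\gamma$. For $(\lambda,\xi)\in\R\times\R^N$ near $(1,0)$, consider the solutions
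\[
W^r_{\lambda,\xi}:=\hat u_{\lambda r}\big(\cdot+(\delta_r\xi',\xi_N)\big)
\]
and the continuous maps
\[
F_r(\lambda,\xi):=\Pi\,\frac{W^r_{\lambda,\xi}-V^r}{\delta_r}\in E_\gamma .
\]
Since $p$ is independent of $x_N$, we have $p(\cdot+(\delta_r\xi',\xi_N))=p+\delta_r\,\xi'\cdot\nabla_{x'}p+O(\delta_r^2)$. By Lemma \ref{lem:h}(ii), $\delta_{\lambda r}/\delta_r\to\lambda^{\alpha-1}$. So Proposition \ref{prop:expansion}(ii) and \eqref{eq:V} show that, uniformly near $(1,0)$,
\[
F_r(\lambda,\xi)\to F(\lambda,\xi):=\Pi\big(\lambda^{\alpha-1}\psi(\cdot+\xi_Ne^N)+\xi'\cdot\nabla_{x'}p-\psi\big).
\]
The map $F$ is $C^1$, because $\partial_N\psi\in L^2_\loc$, and $F(1,0)=0$. Its partial derivatives at $(1,0)$ are $(\alpha-1)\psi$, $\partial_1p,\dots,\partial_{N-1}p$ and $-\phi_1$. By \eqref{eq:basis}, $DF(1,0)$ is invertible. On each sufficiently small ball around $(1,0)$, the map $F$ therefore has Brouwer degree $\pm1$ with respect to $0$, and so has $F_r$ for large $r$. We obtain $r_k\to\infty$ and $(\lambda^k,\xi^k)\to(1,0)$ such that
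\[
w_k:=W^{r_k}_{\lambda^k,\xi^k}-V^{r_k}\qquad\text{satisfies}\qquad\Pi w_k=0 .
\]

\step4{The matched solutions coincide.}
The coincidence sets of the two solutions in $w_k$ arise from $\cC$ and from $\{q\le0\}$ by dilations with factors tending to $0$ and by translations tending to $0$. By Lemma \ref{lem:diff}, the sequence $(w_k)$ is admissible. Both solutions have the blow-down $p$, and a translation changes $p$ only by an affine function. So Proposition \ref{prop:expansion}(i) gives $\|w_k\|_\rho=o(\rho^\gamma)$ for each $k$.

If no $w_k$ vanished identically, Proposition \ref{prop:key} would provide $w\in E_\gamma\setminus\{0\}$ with $\Pi w=0$, which is absurd. Hence $w_k\equiv0$ for some $k$. This says that $u$ is a translated and rescaled copy of $U_q$. Main Theorem** is proved, and with it Main Theorem* and the Main Theorem. \qed

\appendix

\section{Quadratic growth in the classical problem}

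\begin{lem}[Subexponential growth is quadratic]\label{lem:growth}
Let $u$ solve \eqref{eq:classical}. Suppose that $\partial_tu\le0$, or that $u\le e^{o(|x|)}$ locally uniformly in $t$. Then $u$ has quadratic growth.
\end{lem}

\begin{proof}
By translation in time, it suffices to assume $T>0$ and to show that $u\le Cr^2$ in $Q_r$ for $r\ge1$. Since $u\ge0$ and $|(\partial_t-\Delta)u|\le1$, the parabolic Harnack inequality gives
\begin{equation}\label{eq:harnack}
u\le C(u(0,0)+r^2)\qquad\text{in }B_r\times[-r^2,-r^2/2].
\end{equation}
This settles the case $\partial_tu\le0$. We turn to the second case.

Let $W_0$ be the heat potential of $-\chi_{\{u>0\}\cap Q_1}$. For $j\ge1$ let $W_j$ be that of $-\chi_{\{u>0\}}$ restricted to $Q_{2^j}\setminus Q_{2^{j-1}}$. Then $|W_j|\le4^j$. Let $T_0:=0$, and let $T_j$ be the Taylor polynomial of $W_j$ at the origin of parabolic degree $2$; it is caloric. By interior estimates, in $Q_r$ we have $|W_j-T_j|\le C2^{-j}r^3$ if $r\le2^{j-2}$, and $|T_j|\le Cr^2$ otherwise. So $W:=\sum_j(W_j-T_j)$ converges. In $Q_r$ it differs by at most $Cr^2$ from a polynomial of degree at most $2$, and $|W|\le\Theta:=C(1+|x|^2+|t|)^2$.

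The function $g:=u-W$ is caloric in $\{t<0\}$, grows subexponentially in $x$, and satisfies $g+\Theta\ge0$. The heat kernel $K$ satisfies $\partial_i^6K(\cdot,\tau)\ge-C\tau^{-3}K(\cdot,\tau)$, because the sixth Hermite polynomial is bounded below. Since $\partial_i^6\Theta=0$, for fixed $(x,t)$ and $\tau\to\infty$ we get
\[
\partial_i^6g(x,t)=\int(g+\Theta)(z,t-\tau)\,\partial_i^6K(x-z,\tau)\dx z\ge-C\tau^{-3}\big(g(x,t)+O(\tau^2)\big)\to0 .
\]
So $\partial_i^6g$ is a non-negative ancient caloric function. By Widder's representation (see \cite{LZ}), it equals $\int e^{x\cdot\xi+t|\xi|^2}\dx\nu(\xi)$ for some measure $\nu\ge0$. Subexponential growth forces $\nu$ to be concentrated at $0$. Hence $\partial_i^7g=0$ for every $i$, and $g$ is a polynomial.

Thus in $Q_r$ the function $u$ differs by at most $Cr^2$ from a polynomial whose degree is bounded independently of $r$. By \eqref{eq:harnack} this polynomial is $O(r^2)$ on the lower half of $Q_r$. By scaling and the equivalence of norms in finite dimensions, it is $O(r^2)$ on all of $Q_r$.
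\end{proof}

\end{document}
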